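\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\SPCS}{\textsf{SPCS}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\eps}{\varepsilon}

\title{Sparse Covers of Minor Free Graphs: Logarithmic Parameters with Weak Diameter, Subpolynomial with Strong Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A $(\beta,s,\Delta)$-sparse cover of a weighted graph consists of clusters of diameter at most $\Delta$, such that each ball of radius $\Delta/\beta$ lies in a cluster and each vertex lies in at most $s$ clusters. We show that for all $k\ge1$ and $\Delta>0$, every $K_r$-minor free graph has an $(O(k),O(k\cdot r^{1/k}),\Delta)$-sparse cover, which is a union of $O(k\cdot r^{1/k})$ partitions. This is the Awerbuch--Peleg trade-off with $r$ in place of the number of vertices. Taking $k=\log r$ gives padding and sparsity $O(\log r)$, and answers the main open question of Filtser (2024).
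These covers have bounded weak diameter. For strong diameter we obtain padding $2^{O(k)}$ and sparsity $r^{O(1/k)}$ for every $k\le\sqrt{\log r}$. In particular, both parameters of Filtser's strong $(O(r),O(r^2))$ cover can be lowered to $2^{O(\sqrt{\log r})}$.
\end{abstract}

\section{Introduction}

Sparse covers break a graph into low diameter clusters that overlap little and keep every small ball intact. They are a basic tool in routing, distance oracles and metric embeddings. The \emph{weak} diameter of a cluster $C$ is measured in the whole graph $G$, and its \emph{strong} diameter is measured in $G[C]$.

\begin{definition}[Sparse Cover]
A weak/strong $(\beta,s,\Delta)$-sparse cover of $G$ is a family of clusters of weak/strong diameter at most $\Delta$, such that every ball of radius $\Delta/\beta$ is contained in a cluster (\emph{padding}), and every vertex is in at most $s$ clusters (\emph{sparsity}). It is a \emph{sparse partition cover} if it is a union of $s$ partitions. If such a cover exists for every $\Delta>0$, then $G$ admits a $(\beta,s)$-sparse cover scheme, respectively a $(\beta,s)$-\SPCS.
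\end{definition}

Awerbuch and Peleg \cite{AP90} gave a strong $(4k-2,2k\cdot n^{1/k})$-\SPCS{} for $n$-vertex graphs. In $K_r$-minor free graphs the dependence on $n$ can be removed. The first such constructions \cite{KLMN04,AGMW10} had sparsity at least exponential in $r$. Filtser \cite{Fil24} obtained a strong $(O(r),O(r^2))$-\SPCS{} and a strong $(4+\eps,O(1/\eps)^r)$-\SPCS. His main open question names two targets: $(O(1),\mathrm{poly}(r))$ and $(O(\log r),O(\log r))$. Conroy and Filtser \cite{CF25} reached the first, with a weak $(8+\eps,O(r^4/\eps^2))$-\SPCS. We reach the second, and also go below polynomial parameters for strong diameter.

\begin{theorem}[Covers for Minor Free Graphs]\label{thm:main}
Every $K_r$-minor free graph admits the following:
\begin{itemize}
\item For every $k\ge1$, a weak $\left(O(k),O(k\cdot r^{1/k})\right)$-\SPCS. In particular, a weak $(O(\log r),O(\log r))$-\SPCS.
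\item For every $1\le k\le\sqrt{\log r}$, a strong $\left(2^{O(k)},r^{O(1/k)}\right)$-sparse cover scheme.
\end{itemize}
All hidden constants are absolute.
\end{theorem}

Every $n$-vertex graph excludes $K_{n+1}$, so improving the first bullet would improve on the Awerbuch--Peleg bound for general graphs. The exponent $1/k$ is optimal up to the constant in the padding. Indeed, take an unweighted graph on $r-1$ vertices with girth above $2\beta+1$ and average degree $r^{\Omega(1/\beta)}$. In a $(\beta,s,\beta)$-sparse cover every cluster induces a forest and every edge is in a cluster, so $s$ is at least half the average degree.

The second bullet gives strong covers with constant padding and sparsity $O(r^{\delta})$, for any fixed $\delta>0$. It also gives strong covers with both parameters $2^{O(\sqrt{\log r})}$. It does not attain the trade-off of the first bullet, and it does not provide partitions. Both bullets are existence statements: we do not analyze construction time, which \cite{Fil24} includes in the definition of a scheme. Table~\ref{tab} compares the results.

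\begin{table}[t]\centering
\begin{tabular}{|l|l|l|l|l|l|}\hline
\textbf{Family}&\textbf{Padding}&\textbf{Sparsity}&\textbf{\SPCS?}&\textbf{Diameter}&\textbf{Ref}\\\hline
General&$4k-2$&$2k\cdot n^{1/k}$&yes&strong&\cite{AP90}\\\hline
$K_r$-minor free&$O(r)$&$O(r^2)$&yes&strong&\cite{Fil24}\\
&$4+\eps$&$O(1/\eps)^r$&yes&strong&\cite{Fil24}\\
&$8+\eps$&$O(r^4/\eps^2)$&yes&weak&\cite{CF25}\\\cline{2-6}
&$O(k)$&$O(k\cdot r^{1/k})$&yes&weak&Theorem~\ref{thm:main}\\
&$O(\log r)$&$O(\log r)$&yes&weak&Theorem~\ref{thm:main}\\
&$2^{O(k)}$, $k\le\sqrt{\log r}$&$r^{O(1/k)}$&no&strong&Theorem~\ref{thm:main}\\\hline
\end{tabular}
\caption{New and previous sparse covers.}\label{tab}
\end{table}

Both bullets rest on a general theorem. Suppose that a random object suits each vertex with probability $p$. Then $O(p^{-1}\log n)$ samples suffice to serve all the vertices. In a minor free graph, $O(p^{-1}\log r)$ samples suffice locally, if a vertex may use a sample that suits a nearby vertex.

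\begin{theorem}[Selection]\label{thm:select}
There is an absolute constant $\rho$ for which the following holds. Let $G$ be $K_r$-minor free, let $\Omega$ be a finite probability space, and for each $y\in V$ let $E_y\subseteq\Omega$ have probability at least $p>0$. Then there are a coloring $\chi$ of $V$ with $O(p^{-1}\log r)$ colors and a map $\sigma:V\to\Omega$ such that:
\begin{enumerate}
\item for every $z$ there is $y\in B(z,\rho)$ with $\sigma(z)\in E_y$;
\item if $d(z,z')\le1$ and $\chi(z)=\chi(z')$, then $\sigma(z)=\sigma(z')$.
\end{enumerate}
\end{theorem}

\subsection{Applications}
For a family closed under reweighting, a $(\beta,\tau)$-\SPCS{} yields an embedding into $\ell_\infty$ with distortion $O(\beta)$ and dimension $O(\tau\log(2\beta)\log(n\beta))$ \cite{Fil24}. A weak $(\beta,\tau)$-sparse cover scheme yields a universal TSP tour and a metric universal Steiner tree of stretch $O(\tau\beta^2\log_\tau n)$ \cite{JLNRS05} (see \cite{Fil24}). Theorem~\ref{thm:main} thus makes the dependence on $r$ polylogarithmic in these problems.

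\begin{corollary}
Every $n$-vertex $K_r$-minor free graph embeds into $\ell_\infty^{O(\log r\cdot\log\log r\cdot\log n)}$ with distortion $O(\log r)$. It has a universal TSP tour and a metric universal Steiner tree of stretch $O(\log^3r\cdot\log n)$.
\end{corollary}

\subsection{Related Work}
Minor free graphs have Assouad--Nagata dimension at most $2$ \cite{Liu23,Dis23}. This gives weak covers of sparsity $3$ with padding a large function of $r$; see also \cite{LPTT26}. Elkin and Shabat \cite{ES26} construct strong covers with padding $2+\eps$ and sparsity $r^{O(1)}\eps^{-1}\log n$. Covers of linear radius and polynomial multiplicity for classes of polynomial expansion appear in \cite{SCN26}.

We use several known ideas. Lemma~\ref{lem:levels} abstracts the recursion on separator supernodes in \cite{CF25}. Lemma~\ref{lem:cv} is a color reduction in the spirit of Cole and Vishkin \cite{CV86}. The end of Lemma~\ref{lem:cells} is Linial's reduction by polynomials \cite{Lin92}. Lemma~\ref{lem:bag} uses the standard layering of almost embeddable graphs \cite{Epp00,DMW17}. Sampling among nearest terminals, in Lemma~\ref{lem:thin}, follows the pattern of Thorup and Zwick \cite{TZ05}.

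\section{Preliminaries}
Throughout, $G=(V,E)$ is a finite, connected, edge-weighted $K_r$-minor free graph, with $r\ge3$. Weights are positive, since edges of weight zero can be contracted. We write $d$ for the shortest path metric of $G$, and $B(v,x)$ for closed balls. Logarithms are base $2$. In a rooted tree, ``higher'' means closer to the root, every node is its own ancestor, and the \emph{top} of a subtree is its highest node.

\begin{theorem}[\cite{CF25}]\label{thm:CF}
$G$ admits a weak $(9,O(r^4))$-sparse cover scheme. Moreover, there are absolute constants $c,\gamma_0>0$ such that for every $\Delta$ there is a random partition of $V$ into clusters of weak diameter at most $\Delta$, in which each ball of radius $\gamma\Delta$, $\gamma\le\gamma_0$, lies in one cluster with probability at least $r^{-c\gamma}$.
\end{theorem}

The \emph{adhesion sets} of a tree decomposition are the intersections of adjacent bags, and its \emph{adhesion} is their maximum size. The \emph{torso} of a bag is the graph it induces, with each of its adhesion sets made a clique.

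A graph is \emph{$h$-almost embeddable} if deleting at most $h$ \emph{apices} leaves a graph $H_0\cup H_1\cup\dots\cup H_u$, $u\le h$, of the following form. $H_0$ is embedded in a surface of Euler genus at most $h$. The \emph{vortices} $H_1,\dots,H_u$ are disjoint, and correspond to disjoint discs whose interiors avoid $H_0$. Each vortex meets $H_0$ in vertices $x_1,\dots,x_m$ that lie in this order on the boundary of its disc, and it has a path decomposition $(X_1,\dots,X_m)$ of width at most $h$ with $x_j\in X_j$.

\begin{theorem}[Polynomial structure theorem \cite{GSW25}]\label{thm:GMST}
$G$ has a tree decomposition of adhesion $r^{O(1)}$ whose torsos are $r^{O(1)}$-almost embeddable.
\end{theorem}

We also use that a graph of Euler genus $g$ and hop diameter $D$ has treewidth $O((g+1)D)$ \cite{Epp00,DMW17}.

\section{Technical Overview}
\paragraph{Cells.} Theorem~\ref{thm:select} is easy for a \emph{cell}, that is, a set dominated by $r^{O(1)}$ balls of constant radius: take $O(p^{-1}\log r)$ samples and apply a union bound to the centers. Using tree decompositions, we split the graph into cells so that only $\ell=O(\log\log\log r)$ of them meet locally. The large exponents in Theorem~\ref{thm:GMST} are harmless, as they appear only inside logarithms.

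\paragraph{Sharing one budget.} Treating the cells independently loses a factor of $\ell$. A global union bound is unavailable, because a cell may have arbitrarily many neighbors. Instead, a vertex uses only samples that shrink the set of unserved centers in every earlier cell around it. All the cells meeting a ball then draw on one budget, that of the earliest cell.

\paragraph{Strong diameter.} Here we send every vertex along a short walk to a terminal. We need few terminals per ball, and few terminals among the walks through any one vertex. We first achieve the second property, with a large but bounded number of terminals per ball. For this, walks climb a buffered cop decomposition, and our weak covers tell them when to merge. We then use Theorem~\ref{thm:select} repeatedly to thin out the terminals.

\section{Sparse Partition Covers}
This section proves Theorem~\ref{thm:select} and the first bullet of Theorem~\ref{thm:main}. Section~\ref{sec:trees} has two lemmas on rooted trees. Section~\ref{sec:cells} shows how to select given a partition into cells, and Section~\ref{sec:find} finds the cells.

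\subsection{Levels and staircases}\label{sec:trees}
Fix a family of subtrees of a rooted tree. A \emph{leg} is a downward path that starts at the top of one of the subtrees and stays in that subtree, with its first node removed. A prefix of a leg is a leg.

\begin{lemma}\label{lem:levels}
If each node is a non-top node of at most $n$ of the subtrees, then there are levels $\lambda(t)\in\{0,\dots,n\}$ such that every nonempty leg has a unique node of maximum level.
\end{lemma}
\begin{proof}
Identify each non-root node with the edge to its parent. We use induction on $n$, the case $n=0$ being trivial. Going from the root down, mark an edge $e$ unless some subtree contains both $e$ and a marked edge above $e$. A leg then has at most one marked edge. Replace each subtree by the component of its top after the marked edges are deleted. A marked edge is now in no subtree, and each unmarked edge has left at least one. Apply induction to the new family, and then give the marked edges level $n$. A leg without a marked edge is a leg of the new family, so the lemma follows.
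\end{proof}

Let $\sim$ be a symmetric, reflexive relation on a set $Z$. A \emph{staircase system} of height $R$ in a rooted tree gives each $z\in Z$ nodes $h_z(0),\dots,h_z(R)$, such that $h_z(j+1)$ is an ancestor of $h_{z'}(j)$ whenever $z\sim z'$. An \emph{$\ell$-choice} gives each $z$ one of $\ell$ colors, and a node $x(z)$ on the path from $h_z(0)$ to $h_z(R)$, so that $x(z)=x(z')$ whenever $z\sim z'$ have the same color.

\begin{lemma}\label{lem:cv}
Consider a staircase system of height $2R+6$, and levels in $\{1,\dots,n\}$ such that every path between two nodes of one staircase has a unique maximum. Suppose that every staircase system of height $R$ in the path $1,\dots,n$, rooted at $n$, has an $\ell$-choice. Then the given system has a $3\ell$-choice. Moreover, $x(z)$ is an ancestor of $h_z(1)$, and is the unique maximum on the path between $x(z)$ and $h_z(R+3)$.
\end{lemma}
\begin{proof}
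Put $c=R+3$, and call $h_z(c)$ the center of $z$. For $j\le R+2$ let $I_z(j)$ be the path from $h_z(c-j)$ to $h_z(c+j)$. If $z\sim z'$ then $I_{z'}(j)\subseteq I_z(j+1)$. Hence the maximum levels on $I_z(2),\dots,I_z(R+2)$ form a staircase system of height $R$ in the path. Let $\mu(z)$ be an $\ell$-choice for it. Call a node \emph{high} for $z$ if its level is at least $\mu(z)$. Then $I_z(R+2)$ contains a high node, and $I_z(2)$ contains at most one. Let $x(z)$ be
\begin{itemize}
\item[(a)] the high node of $I_z(1)$, if there is one;
\item[(b)] otherwise, the first high node of $I_z(R+2)$ above the center, if there is one;
\item[(c)] otherwise, the first high node of $I_z(R+2)$ below the center.
\end{itemize}
Append the case to the color of $z$. The last sentence of the lemma is immediate.

Let $z\sim z'$ have the same color, so that $\mu(z)=\mu(z')$. In case (a), both chosen nodes are high nodes of $I_z(2)$, so they are equal. In the other cases, the path between the two centers lies in $I_z(1)$ and has no high node. This settles case (b). It also settles case (c), since both chosen nodes are ancestors of $h_z(0)$.
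\end{proof}

Let $n_1=n$ and $n_{i+1}=\lfloor\log n_i\rfloor+1$. Give each integer $x\le n_i$ the level $1+\max\{a:2^a\mid x\}\le n_{i+1}$. Every interval then has a unique maximum. A system of height $0$ in the path $1,\dots,n_4$ has a trivial $n_4$-choice. Three applications of Lemma~\ref{lem:cv} give a $27n_4$-choice for systems of height $42$ in the path $1,\dots,n$. So the conclusion of Lemma~\ref{lem:cv} holds for systems of \emph{height $90$, with $O(\log\log\log n)$ colors}.

\subsection{From cells to a selection}\label{sec:cells}
Fix $\Omega$, the events $E_y$, and $p$. Call $Z\subseteq V$ \emph{selectable at scale $a$} if the conclusion of Theorem~\ref{thm:select} holds for maps defined on $Z$, with $O(a)$ in place of $\rho$ and $a$ in place of $1$. The scale is $1$ unless stated. Statements at other scales follow by rescaling the weights. We use three rules, nested only to bounded depth, so that all constants stay absolute.
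\begin{itemize}
\item[(U1)] A union of $O(1)$ selectable sets is selectable. (Use disjoint palettes.)
\item[(U2)] A union of selectable sets at pairwise distance more than $1$ is selectable. (Use one palette.)
\item[(U3)] If every point of $Z$ is within $b=O(1)$ of a set that is selectable at scale $2b+1$, then $Z$ is selectable. (Copy the values of a nearest point.)
\end{itemize}

\begin{lemma}\label{lem:cells}
Let $N=r^{O(1)}$ and $\ell=O(\log\log\log N)$. Suppose that $Z$ is partitioned into linearly ordered cells such that:
\begin{itemize}
\item[(C1)] each cell $K$ is contained in a union of at most $N$ balls of radius $\rho_0=O(1)$, whose centers form a set $Y_K$;
\item[(C2)] the cells have $\ell$ colors, and distinct cells of one color are at distance more than $6$;
\item[(C3)] each cell has at most $N$ earlier cells within distance $2$.
\end{itemize}
Then $Z$ is selectable.
\end{lemma}
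\begin{proof}
Take a prime $q=\Theta(\log^{1/3}N)$ with $q^3\ge50\log N$. By increasing $N$ we may assume that $q\ge100$ and $2^\ell\le q/20$. Put
\[m=\lfloor q/20\rfloor,\qquad\theta=2^{-q^2},\qquad L=q^4,\qquad b=\lceil6q/p\rceil.\]
Note that $\theta^mN<1$.

An \emph{array} is a $q\times b$ table of independent samples from $\Omega$, with rows indexed by $\mathbb F_q$. It is \emph{bad} for $y$ if at least $q/2$ rows have no entry in $E_y$. This has probability at most $2^qe^{-3q^2}\le\theta^2$. Each cell $K$ receives $L$ arrays, indexed by the pairs $(K,j)$, $j\in[L]$. Order the pairs lexicographically. For a set $F$ of pairs, let $\Bad(K_0,F)$ be the number of $y\in Y_{K_0}$ for which all the arrays of $F$ are bad.

\emph{Admissible pairs.} The \emph{type} of $z\in K$ is the set consisting of $K$ and the earlier cells that meet $B(z,2)$. By (C2) it has at most $\ell$ elements. Let $S$ be a type with last cell $K$. Call $(K,j)$ \emph{admissible} for $S$ if
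\begin{equation}\label{eq:adm}
\Bad(K_0,F\cup\{(K,j)\})\le\theta\cdot\Bad(K_0,F)
\end{equation}
for every $K_0\in S$ and every set $F\subseteq S\times[L]$ of fewer than $m$ pairs that precede $(K,j)$.

Condition on all the preceding arrays. By Markov's inequality, each instance of \eqref{eq:adm} fails with probability at most $\theta$. There are at most $\ell(\ell L+1)^m\le q^{5m+1}\le1/(2\theta)$ instances, so $(K,j)$ is admissible with probability at least $1/2$. By Hoeffding's inequality, $S$ has fewer than $m$ admissible pairs with probability at most $e^{-L/8}$. By (C3), at most $(N+1)^\ell<e^{L/8}$ types have last cell $K$. We can therefore fix the arrays, cell after cell, so that every type has at least $m$ admissible pairs.

Each $z\in K$ now picks the first pair that is admissible for its type and whose array is not bad for at least one vertex $y(z)\in B(z,\rho_0+2)$. Such a pair exists, because \eqref{eq:adm} gives $\Bad(K,F)\le\theta^mN<1$ for any set $F$ of $m$ admissible pairs.

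\emph{Few pairs are picked locally.} Fix $z_0\in Z$, and let $Q=Z\cap B(z_0,1)$. Let $K_0$ be the earliest cell meeting $Q$, and let $y_0\in Y_{K_0}$ be within $\rho_0$ of a point of $Q$. Then $y_0\in B(z,\rho_0+2)$ for all $z\in Q$.

At most $\ell$ cells meet $B(z_0,3)$, so the points of $Q$ have at most $2^\ell$ types. If two points of $Q$ of the same type pick different pairs, then the earlier pair was passed over by one of them, so it is bad for $y_0$. Thus all but at most $2^\ell$ of the pairs picked in $Q$ are bad for $y_0$.

On the other hand, the type of $z\in Q$ contains every cell that meets $Q$ and is not later than the cell of $z$. So for any set $F$ of $m$ pairs picked in $Q$, we may apply \eqref{eq:adm} to them in order, and obtain $\Bad(K_0,F)=0$. Hence fewer than $m$ of the picked pairs are bad for $y_0$. In total, at most $m+2^\ell\le q/10$ pairs are picked in $Q$.

\emph{The coloring.} The \emph{label} of $(K,j)$ consists of the color of $K$ and the index $j$. There are at most $q^5$ labels. Assign them distinct polynomials of degree at most $4$ over $\mathbb F_q$, and let $P_z$ be the polynomial of the pair picked by $z$. There are at most $4q/10$ values $x$ at which $P_z$ agrees with a different polynomial used in $B(z,1)$. More than $q/2$ rows of the array of $z$ have an entry in $E_{y(z)}$. So there is such an entry, at a position $(x,i)$, with $x$ not among these values. Let $\sigma(z)$ be this entry, and put $\chi(z)=(x,P_z(x),i)$.

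Suppose that $d(z,z')\le1$ and $\chi(z)=\chi(z')$. Then $P_z=P_{z'}$, so by (C2) the two points picked the same array. They also use the same position in it, so $\sigma(z)=\sigma(z')$. The number of colors is $q^2b=O(p^{-1}\log N)$.
\end{proof}

\subsection{Finding the cells}\label{sec:find}

\begin{lemma}\label{lem:tree}
Let $H$ be a graph whose vertices are disjoint subsets of $V$, called parts, and let $T$ be a rooted tree decomposition of $H$ of adhesion $r^{O(1)}$. Let $Z\subseteq V$. Suppose that any $z,z'\in Z$ with $d(z,z')\le6$, possibly equal, lie in the end parts of a path of $H$ all of whose parts are contained in $B(z,40)$. Then $Z=Z^*\cup\bigcup_{t\in T}Z_t$, where
\begin{itemize}
\item $Z^*$ is selectable, and the sets $Z_t$ are at pairwise distance more than $6$;
\item for each $z\in Z_t$, some part in the bag of $t$ is contained in $B(z,O(1))$.
\end{itemize}
\end{lemma}
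\begin{proof}
By Theorem~\ref{thm:CF}, take a cover of diameter $360$ and sparsity $O(r^4)$ that pads balls of radius $40$. For each cluster, consider the subgraph of $H$ induced by the parts contained in it, and call its components \emph{regions}. The nodes whose bags meet a region form a subtree of $T$. If $t$ is a non-top node of this subtree, then the region meets the adhesion set between $t$ and its parent. So each node is a non-top node of at most $n=r^{O(1)}$ of these subtrees. Let $\lambda$ be given by Lemma~\ref{lem:levels}.

Write $z\sim z'$ if $d(z,z')\le6$. Let $R_z$ be the region containing the part of $z$, in a cluster that contains $B(z,40)$. If $z\sim z'$ then $R_z$ and $R_{z'}$ intersect. For $j\le92$, let $R_z^j$ be the union of the regions within $j$ steps of $R_z$ in the intersection graph of the regions. It is connected in $H$, and its parts lie in $B(z,O(1))$. Let $h_z(j)$ be the highest node whose bag meets $R_z^j$. This is a staircase system.

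If $h_z(j+1)\ne h_z(j)$, then $h_z(j+1)$ is the top of the subtree of a region that meets $R_z^j$. This subtree contains $h_z(j)$. Hence a path between two of $h_z(0),\dots,h_z(90)$ consists of its top and at most $90$ legs, and it has at most $91$ nodes of maximum level. Refine the levels, breaking ties by the number of ancestors of the same level, modulo $91$. There are $n'=91(n+1)$ refined levels, and each such path now has a unique maximum.

Put $z$ in $Z_t$ if $h_z(90)=h_z(92)=t$. Then $R_z^{90}$ meets the bag of $t$. Also $h_{z'}(91)=t$ for every $z'\sim z$, so different sets $Z_t$ are at distance more than $6$.

Let $Z^*$ consist of the remaining points. Apply Lemma~\ref{lem:cv} to $h_z(0),\dots,h_z(90)$, obtaining a choice $x(z)$ with $\ell=O(\log\log\log n')$ colors. A cell consists of the points of $Z^*$ with a given node and color. Order the cells by the depth of their node, breaking ties arbitrarily. Then (C2) holds. For $z\in Z^*$, the node $h_z(92)$ is strictly above $x(z)$, so $R_z^{92}$ meets the adhesion set between $x(z)$ and its parent. Taking one vertex from each part of that set gives (C1).

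For (C3), fix $x=x(z)$, and let $z'\sim z$ lie in an earlier cell. Both $x$ and $x'=x(z')$ are ancestors of $h_{z'}(0)$, so $x'$ is an ancestor of $x$. Recall that $x'$ is the unique maximum between $x'$ and $h=h_{z'}(45)$. If $h$ is a descendant of $x$, then $x'$ is determined by $x$ and the level of $x'$. Otherwise, $x'$ is determined by $x$, $h$, its level, and whether it is above or below $h$.

In the second case, list $x$ and then the distinct nodes $h_{z'}(j)$, $j\le45$, that are strictly above $x$. Each node of the list after $x$ is the top of a region subtree that contains the previous node. So there are at most $(n+1)^{45}$ options for $h$. Altogether there are $r^{O(1)}$ options for the cell of $z'$, and Lemma~\ref{lem:cells} applies.
\end{proof}

If $T$ has width $r^{O(1)}$, then each $Z_t$ is itself a single cell. In that case all of $Z$ is selectable, by Lemma~\ref{lem:cells}, (U2) and (U1).

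\begin{lemma}\label{lem:bag}
Each bag of the decomposition in Theorem~\ref{thm:GMST} is selectable at every scale.
\end{lemma}
\begin{proof}
It is enough to treat scale $1$. Give each edge $uv$ of the torso the weight $d(u,v)$. The metric of the torso is then the restriction of $d$. Let $A$ be the set of apices. The vertices within distance $6$ of $A$ form a single cell, so by (U1) we may ignore them.

Let $H'$ be the torso without $A$. Let $W$ consist of the vortex vertices, and one vertex from each component of $H'$ that has none. Put $f(v)=d_{H'}(v,W)$, and fix a shortest path forest of $H'$ rooted at $W$. For an integer $a\ge0$, let $Z^a$ be the set of bag vertices with $d(z,A)>6$ and $a\le f(z)<a+1$. Restrict the forest to the slab $\{v:a-6\le f(v)<a+7\}$, and take its components as parts. They have weak diameter less than $26$. Let $Q_a$ be obtained from the subgraph of $H'$ induced by the slab by contracting the parts.

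A torso path of length at most $6$ that starts in $Z^a$ avoids $A$, and so stays in the slab. Thus $Q_a$ and $Z^a$ satisfy the path condition of Lemma~\ref{lem:tree}. Likewise, the sets $Z^a$ with $a$ of a given parity are at pairwise distance more than $1$. By (U1), (U2) and the remark above, it remains to show that $Q_a$ has treewidth $r^{O(1)}$.

We may treat each component of $H'$ separately, viewing an added root as a trivial vortex. In each disc, draw the path $x_1,\dots,x_m$ and a new \emph{hub} adjacent to all of its vertices. All forest edges belong to this embedded graph. Delete the vertices with $f\ge a+7$ and contract the parts. Contract each vertex with $f<a-6$ along the forest into its root, and then into a hub. Every remaining vertex is a hub or is adjacent to one. So each component has hop diameter $r^{O(1)}$, and the treewidth is $r^{O(1)}$.

If $a>6$, then the slab avoids the vortices, and $Q_a$ is a subgraph of this graph. If $a\le6$, then each part contains exactly one vertex of $W$, with which we identify it. Add $X_j$ to every bag that contains $x_j$. For each vortex vertex $v$, the vertices $x_j$ with $v\in X_j$ form a path. So after removing the hubs we have a tree decomposition of $Q_a$ of width $r^{O(1)}$.
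\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Apply Lemma~\ref{lem:tree} to $H=G$, with singleton parts, $Z=V$, and the decomposition of Theorem~\ref{thm:GMST}. Each $Z_t$ is selectable by Lemma~\ref{lem:bag} and (U3). Now use (U2) and (U1).
\end{proof}

\begin{proof}[Proof of the first bullet of Theorem~\ref{thm:main}]
By scaling, it is enough to pad balls of radius $1/2$. Let $\Omega$ be the distribution of Theorem~\ref{thm:CF}, and let $E_y$ be the event that $B(y,\rho+1)$ lies in one cluster. For a suitable $\Delta=O(k)$ we have $p\ge r^{-1/(2k)}$. Since $\ln r\le2k\cdot r^{1/(2k)}$, Theorem~\ref{thm:select} uses $O(k\cdot r^{1/k})$ colors. Each ball $B(z,1)$ lies in one cluster of the partition $\sigma(z)$.

Fix a color, and consider the balls $B(z,1/2)$ around the vertices of that color. If two of them intersect, then their centers use the same partition, and lie in the same cluster of it. So the union of each component of their intersection graph has weak diameter at most $\Delta$. These unions are disjoint, and adding singletons turns them into a partition of $V$. The partitions of all the colors form the cover.
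\end{proof}

\section{Strong Diameter}
This section proves the second bullet of Theorem~\ref{thm:main}. We work with the following object.

\begin{definition}
An \emph{$(a,L,c,n)$-gathering} assigns to each vertex $z$ a walk of length at most $L$ from $z$ to a \emph{terminal} $e(z)$. The walks through any one vertex have at most $c$ distinct terminals (the \emph{load}). The vertices of any ball of radius $a$ have at most $n$ distinct terminals (the \emph{count}).
\end{definition}

For each terminal $\tau$, take the union of the walks and of the balls $B(z,a)$, over all $z$ with $e(z)=\tau$. This is a strong sparse cover with diameter $2(L+a)$, padding $2(L+a)/a$ and sparsity $c+n$.

\subsection{Records in a buffered cop decomposition}
\begin{theorem}[\cite{CCLMST24}, see also \cite{Fil24}]
For every $\Delta>0$, $V$ can be partitioned into \emph{supernodes} that form the nodes of a rooted tree, as follows. Let $\dom(\eta)$ be the subgraph induced by $\eta$ and its descendants, and let $A_\eta$ be the set of proper ancestors of $\eta$ adjacent to $\dom(\eta)$.
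\begin{itemize}
\item If two supernodes are adjacent in $G$, then one is an ancestor of the other. Also $|A_\eta|\le r-1$.
\item Each $\eta$ contains at most $r$ shortest paths of $\dom(\eta)$, and every vertex of $\eta$ is within distance $\Delta$ of them in $G[\eta]$.
\item (Buffer.) If $\eta'\notin A_\eta$ is a proper ancestor of $\eta$, then $\eta'$ is at distance more than $\Delta/r$ from $\dom(\eta)$ in $\dom(\eta')$.
\end{itemize}
\end{theorem}

Fix this decomposition with $\Delta=1/(10r)$. A connected vertex set has a highest supernode meeting it, its \emph{top}, and lies in the domain of its top. On each of the shortest paths choose a maximal $\Delta$-separated set of \emph{net points}. Every vertex is within $2\Delta$ of a net point inside its own supernode.

For $y\in\dom(a)$, let $U(a,y)$ be the ball of radius $10$ around $y$ in $\dom(a)$. Let $X(a,y)$ be the set of net points of supernodes $\eta\in A_a\cup\{a\}$ that are within distance $21$ of $y$ in $\dom(\eta)$. Each shortest path contributes $O(1/\Delta)$ of them, so $|X(a,y)|=O(r^3)$.

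Apply Lemma~\ref{lem:levels} to the subtrees $\{\eta\}\cup\{\eta':\eta\in A_{\eta'}\}$, obtaining levels $\lambda\le r-1$. Let $\up(t)$ be the union of the ancestors of the supernode $t$, and put $D(w,t)=d(w,\up(t))$. This is $1$-Lipschitz in $w$, and does not decrease as $t$ moves up. Call $t$ \emph{stable} for $w$ if
\[D(w,t')-D(w,t)\ge10\Delta\cdot(\lambda(t')-\lambda(t))\qquad\text{for all ancestors $t'$ of $t$.}\]
Call it \emph{nearly stable} if this holds up to an additive $\Delta$. A \emph{record} of $w$ is a stable $t$ with $w\in\dom(t)$. We have:
\begin{itemize}
\item[(R1)] If $w\in\dom(t)$, then some ancestor $t'$ of $t$ is a record of $w$ with $D(w,t')\le D(w,t)+1$. (Maximize $10\Delta\lambda(t')-D(w,t')$.)
\item[(R2)] Stability and near stability of $t$ are preserved when $w$ moves along a shortest path to $\up(t)$. (This is the Lipschitz property.)
\end{itemize}

Let $\mathcal L(a,y)$ be the set of ancestors $t$ of $a$ such that, for some $w\in U(a,y)$, $t$ is nearly stable for $w$ and $D(w,t)\le10$.

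\begin{lemma}\label{lem:list}
There is $N=r^{O(1)}$ such that $|\mathcal L(a,y)|\le N$ for all $a$ and $y$.
\end{lemma}
\begin{proof}
Take such $t$ and $w$. On a shortest path from $w$ to $\up(t)$, the first vertex of $\up(a)$ lies in some $\eta\in A_a\cup\{a\}$. It is within $2\Delta$ of a net point $x\in\eta\cap X(a,y)$. By (R2), every ancestor $t'$ of $t$ satisfies
\[10\Delta\cdot(\lambda(t')-\lambda(t))\le D(x,t')-D(x,t)+5\Delta.\]
Round $D(x,t)$ up to a multiple $s\le11$ of $\Delta$, and let $b$ be the top of $B(x,s)$. Then $b$ is an ancestor of $t$. Every $t'$ between $b$ and $t$ has $D(x,t')\le s$, and hence $\lambda(t')\le\lambda(t)$.

We claim that the tree path from $b$ to $a$ consists of $b$ and $O(r^2)$ legs (cf.\ the extended buffer property in \cite{Fil24}). Follow a shortest path from $x$ to $b$. Put $\eta_0=\eta$, and let $\eta_{i+1}\in A_{\eta_i}$ contain the first vertex outside $\dom(\eta_i)$, until $b$ is reached. Pass to a shortest subsequence from $\eta$ to $b$ that still satisfies $\eta_{i+1}\in A_{\eta_i}$. Then $\eta_{i+2}\notin A_{\eta_i}$. By the buffer property, the subpath between the first visits to $\eta_i$ and to $\eta_{i+2}$ is longer than $\Delta/r$. So there are $O(r/\Delta)=O(r^2)$ terms. Consecutive terms span a leg, and at most one more leg leads from $\eta$ to $a$. This proves the claim.

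It follows that the path from $b$ to $t$ has $O(r^2)$ nodes of its maximum level $\lambda(t)$. So $t$ is among the first $O(r^2)$ nodes of its level on the path from $b$ to $a$. There are $r^{O(1)}$ options for $x$, $s$ and $\lambda(t)$.
\end{proof}

\subsection{A gathering with small load}
\begin{lemma}\label{lem:base}
For $4\le M\le r$, $G$ has a $\left(1,\,9,\,O(M^2\log^5r),\,r^{O(\log_Mr)}\right)$-gathering. Moreover, for each $\beta\in[2,r]$ there are walks with the same length and load bounds, for which the terminals of each unit ball are covered by $r^{O(1+\log_M\beta)}$ balls of radius $4/\beta$.
\end{lemma}
\begin{proof}
Put $d_j=3M^{-j}$, and let $J=O(\log_Mr)$ be the least index with $d_J\le\Delta/(2N)$.

The walker from $z$ holds a \emph{target} $t$, which is stable for its current vertex $w$. A \emph{step} traverses the first edge of a fixed shortest path from $w$ to $\up(t)$. When $w\in\up(t)$ the walker \emph{lands}: it moves to a net point along a fixed shortest path forest of its current supernode, and stops. Until it lands, its target is a record of $w$.

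By (R1), we can choose the initial target $t_0$ to be a record of $z$ that is an ancestor of the top of $B(z,2)$, with $D(z,t_0)\le3$. The walker goes through stages $0,\dots,J$. Stage $j$ starts at a vertex $w_j$, with a target $t_j$ such that $D(w_j,t_j)\le d_j$.

\emph{Stage $j<J$.} This stage ends as soon as $D(w,t)\le d_{j+1}$. By the first bullet of Theorem~\ref{thm:main}, fix a weak cover of diameter $d_{j+1}/2$ with padding and sparsity $\beta_0=O(\log r)$. It pads balls of radius $\pi=d_{j+1}/(2\beta_0)$. For each cluster $C$ fix $y_C\in C$, and let $a_C$ be the top of $B(y_C,d_{j+1}/2)$. Number the entries of $\mathcal L_C=\mathcal L(a_C,y_C)$ by $1,2,\dots$, from the highest down.

For $w\in C$, let $t_C(w,i)$ be the lowest record of $w$ among the first $i$ entries. Put $F_{C,w}(i)=D(w,t_C(w,i))$, or $\infty$ if there is no such record. This is non-increasing in $i$. Let $i^-$ be $i$ with its lowest nonzero binary digit cleared. Put $\Lambda=\lfloor\log N\rfloor+1$ and $\eps=\pi/(2M\Lambda)$.

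The stage consists of phases. A phase starting at $w$ uses a fixed cluster $C\supseteq B(w,\pi)$, and sets $i$ to the index of the current target $t$ in $\mathcal L_C$. While the walker is in $C$ and the stage has not ended, it repeats the following:
\begin{quote}
While $F_{C,w}(i^-)\le F_{C,w}(i)+\eps$, replace $i$ by $i^-$. Set $t=t_C(w,i)$. Take a step, unless the stage has just ended.
\end{quote}
The initial index exists. Indeed, $B(y_C,d_{j+1}/2)$ contains $w$ and avoids $\up(t)$, so $t$ is an ancestor of $a_C$. Also $w\in U(a_C,y_C)$, and $D(w,t)\le6$ by \eqref{eq:progress} below. All the targets of the stage are ancestors of $t_j$.

A step decreases $D(w,t)$ by its length. By (R2), resetting the target with an unchanged $i$ cannot increase $D(w,t)$. Each phase changes $i$ at most $\Lambda$ times, so its total increase is at most $\pi/(2M)$. A phase that leaves its cluster has length more than $\pi$. Hence, after length $x$ has been traveled in the stage,
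\[0\le D(w,t)\le D(w_j,t_j)-x+\frac{x+\pi}{2M}.\]
Since $M\ge4$ and $\pi\le d_j/8$, this gives $x+\pi\le2d_j$, and therefore
\begin{equation}\label{eq:progress}
D(w,t)\le D(w_j,t_j)-x+d_{j+1}.
\end{equation}
In particular, the stage ends no later than the first visit to $\up(t_j)$. The stages $j<J$ have total length at most $8$.

\emph{Stage $J$.} Before each step, the walker replaces its target by the highest record $t$ of $w$ with $D(w,t)\le d_J$. By (R2) the target only moves up, and each target is held for length at most $d_J$.

\emph{Count and length.} Fix $y$, let $z\in B(y,1)$, and prefix the walk by a shortest path from $y$ to $z$. If $a$ is the top of $B(y,1)$, then $t_0\in\mathcal L(a,y)$.

By induction and \eqref{eq:progress}, the prefixed walk stays in $\dom(t_j)$ up to the last vertex at which stage $j<J$ sets a target. So that vertex is in $U(t_j,y)$, and $t_{j+1}\in\mathcal L(t_j,y)\cup\{t_j\}$.

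In stage $J$, any target adopted within length $\Delta/2$ is nearly stable for $w_J$, and so belongs to $\mathcal L(t_J,y)$. An $(N+1)$-st distinct target would be adopted within length $Nd_J\le\Delta/2$, contradicting Lemma~\ref{lem:list}. Hence the walker lands within length $\Delta/2$, with a target in $\mathcal L(t_J,y)$. The whole walk has length at most $8+\Delta/2+2\Delta\le9$.

In whichever stage the walker lands, its terminal is in $X(t,y)$, where $t$ is its last target. So $B(y,1)$ has at most $(N+1)^{J+2}\cdot O(r^3)$ terminals.

\emph{Load.} When a walker steps from $w$ in stage $j<J$, its entire future is determined by $w$ and $(j,C,i)$. Here $w\in C$, $F_{C,w}(i)\le2d_j$ and $F_{C,w}(i^-)>F_{C,w}(i)+\eps$. If two such indices $i<i'$ have their lowest nonzero digit in the same position, then $i\le(i')^-$, so $F_{C,w}(i)>F_{C,w}(i')+\eps$. Thus, given $j$ and $C$, there are at most $\Lambda(2d_j/\eps+1)=O(M^2\log^3r)$ options for $i$. There are $O(\log^2r)$ options for $(j,C)$. When a walker steps from $w$ in stage $J$, or visits $w$ while landing, $w$ alone determines its future. The load is therefore $O(M^2\log^5r)$.

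For the last assertion, let $j=\lceil\log_M\beta\rceil\le J$, and stop every walker that has not landed at the start of stage $j$. This adds at most one to the load. The walkers from $B(y,1)$ have at most $(N+1)^{j+1}$ possible last targets $t$. Each of them stops within $d_j+2\Delta\le4/\beta$ of $X(t,y)$.
\end{proof}

\subsection{Reducing the count}
From now on $M=r^{1/k}$, where $1\le k\le\sqrt{\log r}$. We may assume that $r$ exceeds an absolute constant, since for bounded $r$ the theorem follows from \cite{Fil24}. As $M\ge2^{\sqrt{\log r}}$, it exceeds each of the polylogarithmic factors below. In particular, the load in Lemma~\ref{lem:base} is at most $M^3$. All statements about gatherings hold at every scale, by rescaling.

\begin{lemma}\label{lem:thin}
There is an absolute constant $C_1\ge2$ such that a $(C_1,L,c,n)$-gathering yields a $(1,\,L+C_1,\,c+2M^5,\,M^2+n/M)$-gathering.
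\end{lemma}
\begin{proof}
We use Theorem~\ref{thm:select} at scale $2$, so its radius is $\rho_1=2\rho$. Put $C_1=20\rho_1+4$. Let $e$ be the terminal map of the given gathering. Let $f$ be that of a $(\rho_1,9\rho_1,M^3,n_0)$-gathering from Lemma~\ref{lem:base}, where $n_0=r^{O(k)}$.

For a vertex $v$, sort the terminals $\tau$ with $d(v,e^{-1}(\tau))\le9\rho_1+2$ by this distance, breaking ties by a fixed order. Let $\mathcal O(v)$ consist of the first $s=\lfloor M^2\rfloor$ of them, or all of them if there are fewer. If $\tau\in\mathcal O(v)$ and $w$ is on a shortest path from $v$ to $e^{-1}(\tau)$, then $\tau\in\mathcal O(w)$. Indeed, any terminal that precedes $\tau$ for $w$ also precedes it for $v$. Call $z$ \emph{full} if $|\mathcal O(f(z))|=s$.

Sample each terminal of $e$ independently with probability $\alpha=\ln(4n_0)/s$. Let $E_y$ be the event that
\begin{itemize}
\item the sample meets $\mathcal O(f(z))$ for every full $z\in B(y,\rho_1)$, and
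\item the sample contains at most $4\alpha n$ terminals of $e(B(y,C_1))$.
\end{itemize}
The first condition involves at most $n_0$ sets. So each condition fails with probability at most $1/4$. Theorem~\ref{thm:select} gives samples $\sigma(z)$, of which $O(\log r)$ distinct ones occur in any unit ball.

A vertex that is not full keeps its old walk. A full vertex $z$ picks $\tau\in\sigma(z)\cap\mathcal O(f(z))$. It walks to $f(z)$, then along a shortest path to $e^{-1}(\tau)$, and then along an old walk to $\tau$. The three portions contribute load at most $M^3s$, $s$ and $c$, respectively. The first two have total length at most $C_1$.

Consider a unit ball $Q$. If some $z\in Q$ is not full, then $Q\subseteq B(f(z),9\rho_1+2)$ has fewer than $s$ old terminals. Next, fix a sample $\sigma(z)$ with $z\in Q$, and take $y\in B(z,\rho_1)$ with $\sigma(z)\in E_y$. Every full vertex of $Q$ that uses this sample picks a sampled terminal of $e(B(y,C_1))$. The count is therefore at most $s+O(\log r)\cdot4\alpha n\le M^2+n/M$.
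\end{proof}

Applying the lemma $u=\lceil\log_Mn\rceil$ times, at decreasing scales, brings the count down to at most $M^3$. This multiplies the \emph{ratio} $L/a\ge1$ by $2^{O(u)}$, and adds $2uM^5$ to the load.

\begin{proof}[Proof of the second bullet of Theorem~\ref{thm:main}]
It is enough to treat $k\le c_0\sqrt{\log r}$ for a small absolute constant $c_0$, since this affects only the hidden constants. Start from Lemma~\ref{lem:base}, and apply Lemma~\ref{lem:thin} $O(k^2)$ times. At every scale we obtain a gathering with count $M^3$ and ratio $\beta=2^{O(k^2)}\le r$.

We now improve $\beta$. Follow the walks in the last assertion of Lemma~\ref{lem:base}, and continue with the walks of the current gathering at radius $4/\beta$. The result is a gathering with radius $1$, length $13$ and count $r^{O(1+\log_M\beta)}$. Its load is larger by at most $M^3$. Bringing its count down to $M^3$ again gives a ratio $\beta'$ with
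\[\log\beta'\le C_2k\left(1+\frac{k\log\beta}{\log r}\right)\le C_2k+\frac12\log\beta,\]
where $C_2$ is absolute and $c_0$ is small enough. In particular $\beta'\le r$, so the step can be repeated.

After $O(\log(2k))$ repetitions the ratio is $2^{O(k)}$. Lemma~\ref{lem:thin} has been applied $O(k^3)$ times in total, so the load is at most $M^6$. The resulting strong cover has padding $2^{O(k)}$ and sparsity $M^6+M^3=r^{O(1/k)}$.
\end{proof}

\section{Conclusion and Open Problems}
For weak diameter, $K_r$-minor free graphs attain the Awerbuch--Peleg trade-off of graphs on $r$ vertices. For strong diameter, padding and sparsity can both be subpolynomial in $r$. Three questions remain.
\begin{enumerate}
\item Is there a strong $(O(\log r),O(\log r))$-sparse cover scheme? We lose a constant factor of scale in each application of Lemma~\ref{lem:thin}, and do not know how to make this loss additive.
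\item Can the strong covers be made partition covers with similar parameters? This would improve the oblivious buy-at-bulk bound of \cite{Fil24}.
\item Can Theorem~\ref{thm:select} be proved without the structure theorem? Our hidden constants are absolute, but large.
\end{enumerate}

\end{document}
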